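# Interval exchanges and Salem substitutions have singular spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every interval exchange transformation has singular spectrum and is spectrally disjoint from every mixing system. The same holds for the straight-line flow in every direction on every compact translation surface. We also prove that a primitive substitution with Perron eigenvalue $\theta$, and each of its suspension flows, has singular spectrum unless the substitution matrix has an eigenvalue of modulus $\sqrt\theta$. This covers all irreducible Salem and Pisot substitutions.

## 1. Introduction

Marshall-Maldonado and Solomyak [MS] bound the spectral measures of small intervals for typical suspension flows over Salem substitutions. Behind such estimates lies a more basic question: what is the spectral type of a substitution, an interval exchange transformation (IET), or a translation flow?

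A finite measure is *Rajchman* if its Fourier transform tends to zero at infinity. Call a unitary action $(U_t)$ of $\mathbb Z$ or $\mathbb R$ *nowhere mixing* if
$$\limsup_{t\to\infty}|\langle U_tf,f\rangle|>0\qquad\text{for every }f\neq0 .$$
A finite measure that is absolutely continuous with respect to a Rajchman measure is Rajchman. So an action is nowhere mixing exactly when all its spectral measures are singular to all Rajchman measures. This implies singular spectrum, and spectral disjointness from every mixing system.

IETs and step functions below have finitely many half-open intervals.

**Theorem A.** *Let $T$ be any IET, with any invariant Borel probability measure. The following are nowhere mixing, and in particular have singular spectrum:*

1. *the operator $f\mapsto\chi\cdot f\circ T$, for every step function $\chi$ of modulus one, including $\chi=1$;*
2. *the special flow over $T$ under every positive step function.*

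*Hence the same holds for the flow in every direction on every compact translation surface, and for every directional billiard flow in a rational polygon.*

Let $\zeta$ be a primitive aperiodic substitution. Let $A_{ab}$ be the number of letters $b$ in $\zeta(a)$, and let $\theta$ be the Perron eigenvalue of $A$. As in [MS], a *suspension flow* has a positive roof function depending only on the current letter.

**Theorem B.** *Suppose that $A$ has no eigenvalue of modulus $\sqrt\theta$.*

1. *The substitution $\mathbb Z$-action and all its suspension flows have singular spectrum.*
2. *If the characteristic polynomial of $A$ is irreducible over $\mathbb Q$, they are nowhere mixing.*

The Rudin–Shapiro substitution shows that the eigenvalue hypothesis cannot be dropped in part 1. Both parts apply to every irreducible Salem or Pisot substitution and every roof. Thus the weakly mixing flows of [MS] have purely singular continuous spectrum on mean-zero functions. Moreover, the Cesàro averaging in the decay estimates of [MS] cannot be removed for any nonzero observable. We do not address the sharpness of those decay rates.

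**Previous results.** Katok [Ka] proved that no IET is mixing. Veech [Ve] proved that almost every IET is rigid, and hence singular. The question of which spectral properties hold for *every* IET is attributed to Veech; see [Be]. Spectral disjointness from mixing flows was known for special flows over rotations under roofs of bounded variation; see [KL, §11.3]. Berk [Be] recently proved spectral disjointness from mixing systems for all exchanges of three intervals.

For substitutions of constant length, the $\mathbb Z$-action case of Theorem B(1) is due to Berlinkov and Solomyak [BeS]. For non-constant length, singularity criteria in terms of a Lyapunov exponent were developed and verified for various families [BFGR, BGM, BuS1, BuS2, Ya, RS, So]. These include some self-similar IETs of Salem type [BuS2].

**Method.** Zooming in at a Lebesgue point of an absolutely continuous component produces a limit system that carries exact white noise (§2). Padé approximation turns this into a *finite* linear identity among correlations (§3). For an IET, such identities determine a canonical length (§5). Renormalization expands this length, which contradicts stationarity (§6). Section 4 handles degenerate renormalizations and upgrades singularity to nowhere mixing. Substitutions are treated in §7.

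The matrices $M$ below form the spectral cocycle of [BuS1], and their invariant vector $(1-z_a)$ was observed in [RS]. The zooming step is in the spirit of Remling's theorem for Jacobi matrices [Re]. The jumps in §5 are modelled on the kneading increments of Milnor and Thurston [MT].

## 2. Weighted systems

Write $e(t)=e^{2\pi it}$, $\hat f(\xi)=\int e(-\xi t)f(dt)$ and $\tilde f(t)=\overline{f(-t)}$. Products of measures and distributions on the time axis are convolutions, and $1=\delta_0$. Let $\mathcal R$ be the ring of finitely supported complex measures on $\mathbb R$. A *monomial* is $c\,\delta_\tau$ with $|c|=1$.

A *weighted system* $\mathcal O=(\mu,h,x)$ on a finite alphabet $\mathcal A$ consists of:

- a finite measure $\mu$ on $\mathcal A^{\mathbb Z}$, invariant under the shift $T$;
- heights $h\in(0,\infty)^{\mathcal A}$;
- phases $x\in\mathbb T^{\mathcal A}$, where $\mathbb T=\mathbb R/\mathbb Z$.

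Its *area* is $\sum_a\mu[a]h_a$. Put $z_a=e(x_a)\delta_{h_a}$. For $n\ge0$ put
$$z(n,y)=z_{y_0}\cdots z_{y_{n-1}},\qquad z(-n,y)=(z_{y_{-n}}\cdots z_{y_{-1}})^{-1}.$$
The *correlation measures* are
$$\gamma_{ab}=\sum_{n\in\mathbb Z}\int_{\{y_0=a,\ y_n=b\}}z(n,y)\,d\mu(y).$$
They are translation bounded, have locally finite support, and depend vaguely continuously on $(\mu,h,x)$. Telescoping and the relation $\gamma_{ba}=\tilde\gamma_{ab}$ give
$$\sum_b\gamma_{ab}(1-z_b)=0,\qquad \sum_a(1-\tilde z_a)\gamma_{ab}=0. \tag{1}$$

### Spectral measures

Consider functions satisfying $F(y,t+h_{y_0})=e(x_{y_0})F(Ty,t)$, with the $L^2(\mu\times dt)$ norm on the suspension $\{0\le t<h_{y_0}\}$. The group $U_\tau F(y,t)=F(y,t+\tau)$ is unitary. For $x=0$ it is the Koopman group of the suspension flow.

For $\varphi\in C_c^\infty(\mathbb R)^{\mathcal A}$ let $P\varphi(y,\cdot)=\sum_n z(n,y)\varphi_{y_n}$. Unfolding the integral gives
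$$\langle P\varphi,P\psi\rangle=\sum_{a,b}\langle\gamma_{ab}\varphi_b,\psi_a\rangle_{L^2(\mathbb R)}.$$
By the Bochner–Schwartz theorem, $\Sigma_{ab}=\hat\gamma_{ab}$ is a positive semidefinite matrix of measures, and
$$\langle U_\tau P\varphi,P\varphi\rangle=\int e(\tau\xi)\sum_{a,b}\overline{\hat\varphi_a(\xi)}\,\hat\varphi_b(\xi)\,d\Sigma_{ab}(\xi). \tag{2}$$
By mollification, (2) extends to bounded compactly supported $\varphi$.

Let $\sigma=\sigma_{h,x}=\sum_a\Sigma_{aa}$. Applying (2) to $e(\omega t)\varphi(t)$ shows that $\sigma$ is translation bounded. It depends vaguely continuously on $(h,x)$, and
$$\sigma_{h,x}(\,\cdot+\omega)=\sigma_{h,x-\omega h}. \tag{3}$$
We call $\mathcal O$ *singular* if $\sigma$ is singular to Lebesgue measure.

Suppose $h\equiv1$, and let $Vf=e(x_{y_0})f\circ T$. The spectral measure of $F(y,t)=f(y)$, $0\le t<1$, is $(\sin\pi\xi/\pi\xi)^2$ times the periodic lift of the spectral measure of $f$ under $V$. Its correlations interpolate those of $f$ linearly. It therefore suffices to prove our theorems for the groups $(U_\tau)$.

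### Return systems

Let $Y'$ be a set met by almost every orbit. Suppose it is split into finitely many pieces $Y'_c$, on each of which the itinerary until the first return is a fixed word $w(c)$. Coding the return map by these pieces gives a *return system* $\mathcal O'=(\mu',h',x')$. Here $\mu'$ is not normalized, and $z'_c$ is the product of the $z_a$ along $w(c)$. Set
$$M_{ca}=\sum_{j:\,w(c)_j=a}z_{w(c)_0}\cdots z_{w(c)_{j-1}}\in\mathcal R .$$
The two suspensions are naturally identified, and $P\varphi=P'(M\varphi)$. Hence
$$\gamma_{ab}=\sum_{c,c'}\tilde M_{ca}M_{c'b}\,\gamma'_{cc'}. \tag{4}$$
Telescoping gives $M(1-z)=1-z'$, where $1-z=(1-z_a)_a$.

*Rescaling by $R$* replaces $(\mu,h,x)$ by $(R\mu,h/R,x)$. It preserves the area.

### Zooming in

Call $\omega$ *good*, with letter $o$ and density $D>0$, if
$$|\Sigma_{oo}-D\,d\xi|\big([\omega-r,\omega+r]\big)=o(r)\qquad(r\to0).$$
Almost every point at which $\sigma$ has positive density is good. At a good point, for continuous $k(\xi)=O((1+\xi^2)^{-1})$,
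$$R\int k(R(\xi-\omega))\,d\Sigma_{oo}(\xi)\to D\int k\qquad(R\to\infty). \tag{5}$$

The operation $\delta_\tau\mapsto e(-\omega\tau)\delta_{\tau/R}$, written $\nu\mapsto\nu^{\omega,R}$, respects convolution and the involution. Given a return system, put
$$\mathcal O^\omega=(R\mu',\,h'/R,\,x'-\omega h'),\qquad f_c=R^{-1/2}M_{co}^{\omega,R}.$$
By (4) and (5), at a good point we have, in the sense of distributions,
$$\sum_{c,c'}\tilde f_cf_{c'}\,\gamma_{cc'}(\mathcal O^\omega)=\gamma_{oo}^{\omega,R}\longrightarrow D\delta_0\qquad(R\to\infty). \tag{6}$$

Suppose $f$ is supported in a fixed compact interval. Then the left side of (6), paired with a test function, is jointly continuous in the system and in $f\in H^{-2}(\mathbb R)$. Also, sets of such $f$ that are bounded in the Sobolev space $H^{-1}$ are precompact in $H^{-2}$. These two facts will let us pass to limits in (6).

## 3. White noise forces a finite identity

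For a weighted system define the $\mathcal R$-module
$$\mathcal N=\Big\{(\rho,p)\in\mathcal R^{\mathcal A\times\mathcal A}\oplus\mathcal R:\ \sum_{a,b}\rho_{ab}\gamma_{ab}=p\Big\}.$$
We call an element with $p\ne0$ a *Golay identity*, by analogy with Golay complementary sequences.

Let $\Lambda$ consist of the sums $\sum c_\tau\delta_\tau$ having finitely many atoms in each half-line $(-\infty,L]$. It is a field, with inverses given by geometric series. It contains the fraction field $\mathcal K$ of $\mathcal R$. Convergence in $\Lambda$ means eventual agreement on each such half-line.

**Proposition 1.** *Suppose that $\sum f_{ab}\gamma_{ab}=D\delta_0$, where $D\neq0$ and the $f_{ab}$ are compactly supported distributions. Then the system has a Golay identity.*

*Proof.* Index the pairs $(a,b)$ by $j=1,\dots,m$. Split $\gamma=\gamma^++\gamma^-$ into its restrictions to $[0,\infty)$ and $(-\infty,0)$. Put $g^\pm=f\cdot\gamma^\pm=\sum_j f_j\gamma_j^\pm$. The support of $g^+$ is bounded below, that of $g^-$ is bounded above, and $g^++g^-=D\delta_0$. So both are compactly supported. Choose $B$ such that $[-B,B]$ supports $g^\pm$ and all the $f_j$.

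Fix $L>2B$ and let $N=(m+1)L$. We claim that there is $0\ne q\in\mathcal R$, supported in $[0,N)$, such that every $q\gamma_j^+$ vanishes on $[N,N+L)$.

Let $S\subset\mathbb R/L\mathbb Z$ be the image of the atoms of the $\gamma_j^+$ in $[0,N+L]$. A large box $F$ in the finitely generated abelian group $\langle S\rangle$ satisfies $|F+S|<(1+1/m)|F|$. Allow $q$ to have atoms at the $(m+1)|F|$ points of $[0,N)$ lying over $F$. The required vanishing imposes at most $m|F+S|<(m+1)|F|$ homogeneous linear equations. This proves the claim.

Let $p_j$ be the restriction of $q\gamma_j^+$ to $[0,N)$. Then
$$qg^+-f\cdot p=f\cdot(q\gamma^+-p).$$
The left side is supported in $(-\infty,N+B]$ and the right side in $[N+L-B,\infty)$. So both vanish.

Compactly supported distributions form an integral domain, because their Fourier transforms are entire. In its fraction field, the vector $r_L=p/q\in\mathcal K^m$ thus satisfies $f\cdot r_L=g^+$. In $\Lambda^m$, the difference $\gamma^+-r_L$ is supported in $[L,\infty)$. So $r_L\to\gamma^+$ as $L\to\infty$.

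Let $W=\{r\in\mathcal K^m:f\cdot r=0\}$, and let $r^+$ be one of the $r_L$. If $\rho\in\mathcal K^m$ annihilates $W$, then $\rho\cdot r_L=\rho\cdot r^+$ for all $L$. Hence
$$\rho\cdot\gamma^+=\rho\cdot r^+\quad\text{in }\Lambda .$$
Reflecting the line gives $r^-\in\mathcal K^m$ with $f\cdot r^-=g^-$, such that $\rho\cdot\gamma^-=\rho\cdot r^-$ in the reflected field for all such $\rho$.

Since $f\cdot(r^++r^-)=D\delta_0$, the vector $r^++r^-$ is not in $W$. Choose $\rho$ annihilating $W$ with $\rho\cdot(r^++r^-)\ne0$. Clear denominators so that the entries of $\rho$ and both $\rho\cdot r^\pm$ lie in $\mathcal R$. Then $\rho\cdot\gamma=\rho\cdot(r^++r^-)$ is a nonzero element of $\mathcal R$. ∎

## 4. Singular limits exclude Rajchman components

**Lemma 2.** *Suppose that $(\mu,h,x)$ is singular for every $x$, and let $\varepsilon>0$. There is a trigonometric polynomial $Q:\mathbb T^{\mathcal A}\to[0,1]$ such that, for all $x$ and all $h'$ near $h$,*
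$$\int_0^1Q(x-th')\,dt\le\varepsilon,\qquad\int_{[0,1]}\big(1-Q(x-th')\big)\,d\sigma_{h',x}(t)\le\varepsilon .$$

*Proof.* Fix a continuous compactly supported $\kappa\ge1_{[0,1]}$. For continuous $Q$, the function
$$u_Q(h',x)=\int\kappa(t)Q(x-th')\,dt+\int\kappa(t)\big(1-Q(x-th')\big)\,d\sigma_{h',x}(t)$$
is continuous, and it is affine in $Q$. Put
$$g_L(x)=L\int(1-L|t|)_+\,d\sigma_{h,x}(t),\qquad Q_L=\frac{g_L}{1+g_L}.$$

Fix $x$ and let $L\to\infty$ through the integers. By (3) and singularity, $g_L(x-th)$ tends to $0$ for Lebesgue almost every $t$, and to $\infty$ for $\sigma_{h,x}$-almost every $t$. So $u_{Q_L}(h,\cdot)\to0$ pointwise and boundedly, hence weakly in $C(\mathbb T^{\mathcal A})$.

By Mazur's lemma, some convex combination $Q$ of the $Q_L$ has $\max_xu_Q(h,x)<\varepsilon$. This strict inequality survives replacing $Q$ by a high Fejér mean, and then $h$ by a nearby $h'$. ∎

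**Proposition 3.** *Let $\mathcal O$ have ergodic $\mu$. Let $\mathcal O_k=(\mu_k,h^k,x^k)$ be return systems on a fixed alphabet, rescaled by $R_k\to\infty$. Assume that:*

- *$\inf_{k,a}h_a^k>0$;*
- *$\mu_k\to\mu_\infty\ne0$ weakly, and $\mu_\infty$ is carried by $\mathcal B^{\mathbb Z}$ for a subalphabet $\mathcal B$;*
- *$h^k_a\to h^\infty_a<\infty$ for $a\in\mathcal B$;*
- *$(\mu_\infty,h^\infty,x)$ is singular for every $x\in\mathbb T^{\mathcal B}$.*

*Then the measure $\sigma$ of $\mathcal O$ is singular to every Rajchman measure.*

*Proof.* Otherwise the closure of the range of $P$ contains a unit vector $G$ with Rajchman spectral measure $\nu$. Given $\delta>0$, choose $\psi$ with $\|G-P\psi\|<\delta$. Given $\varepsilon>0$, take $Q$ from Lemma 2 for $(\mu_\infty,h^\infty)$.

Put $q_k(\xi)=Q(x^k-\xi h^k)$, using only the coordinates in $\mathcal B$. Let $\mathsf Q_k$ be the spectral multiplier of $(U_\tau)$ with symbol $q_k(R_k\,\cdot)$. Then $0\le\mathsf Q_k\le1$.

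*Step 1: $\mathsf Q_kG$ is small.* We have
$$\|\mathsf Q_kG\|^2\le\int q_k(R_k\omega)\,d\nu(\omega)=\sum_{j\in\mathbb Z^{\mathcal B}}\hat Q(j)\,e(j\cdot x^k)\,\hat\nu(R_k\,j\cdot h^k).$$
The terms with $j\cdot h^\infty\neq0$ tend to zero. The others sum to $\int Q_0(x^k-R_k\omega h^k)\,d\nu(\omega)$, where
$$Q_0(x)=\lim_{N\to\infty}\frac1N\int_0^NQ(x-th^\infty)\,dt\le\varepsilon.$$
Thus $\limsup\|\mathsf Q_kG\|^2\le\varepsilon$.

*Step 2: $(1-\mathsf Q_k)P\psi$ is small on a set of definite measure.* In the coordinates of $\mathcal O_k$ we have $P\psi=P_k\psi^k$, where $\psi^k(t)=(M^k\psi)(R_kt)$ and $M^k$ is the return matrix. The atoms of each entry of $M^k$ have modulus one and are $(\min h)$-separated. So the $\psi^k_a$ are uniformly bounded. For large $k$ they are supported in $[-1,h^k_a+1]$. The Sobolev inequality and Plancherel's theorem give
$$\sum_{a\in\mathcal B}\sum_{n\in\mathbb Z}\sup_{[n,n+1]}|\hat\psi^k_a|^2\le C_\psi ,$$
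with $C_\psi$ independent of $k$ and $\varepsilon$.

Now $(1-\mathsf Q_k)P\psi=P_k\varphi^k$, where $\hat\varphi^k=(1-q_k)\hat\psi^k$. Let $P'_k$ be the operator $P$ of the system $(\mu_\infty,h^k,x^k)$ on $\mathcal B$. By (2), (3) and Lemma 2,
$$\|P_k'\varphi^k\|^2\le C_\psi\varepsilon\qquad\text{for large }k.$$

Each $\varphi^k_a$ is supported in $[-r,h^k_a+r]$, with $r$ independent of $k$. The heights are bounded below. So there is $m$ such that, on the suspension, $P_k\varphi^k(y,t)$ depends only on $t$ and the word $w=y_{-m}\cdots y_m$.

Let $B_k$ be the part of the suspension where $\mu_\infty[w]>0$. For these finitely many words, $P_k\varphi^k$ and $P'_k\varphi^k$ are given by the same formula, and eventually $\mu_k[w]\le2\mu_\infty[w]$. Hence
$$\|1_{B_k}(1-\mathsf Q_k)P\psi\|^2\le2C_\psi\varepsilon .$$

*Step 3: conclusion.* The relative measure of $B_k$ tends to
$$\alpha=\operatorname{area}(\mu_\infty,h^\infty)/\operatorname{area}(\mathcal O)>0.$$
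In the original time, $B_k$ is a union of orbit segments whose lengths tend uniformly to infinity. Every weak-* limit of $1_{B_k}$ is therefore flow invariant, and equals $\alpha$ by ergodicity. So $\|1_{B_k}G\|^2\to\alpha$. Steps 1 and 2 now give
$$\sqrt\alpha\le\sqrt\varepsilon+\delta+\sqrt{2C_\psi\varepsilon}.$$
Choosing first $\delta$ and then $\varepsilon$ small gives a contradiction. ∎

## 5. A Golay identity for an IET determines a length

A *weighted $d$-IET* is an exchange $T$ of $d$ intervals $I_a$ partitioning an interval $I$, together with heights and phases. The measure $\mu$ is the coding of Lebesgue measure, and $y_n$ denotes the letter of $T^ny$. The *breakpoints* $\beta_1,\dots,\beta_{d-1}$ are the endpoints of the $I_a$ interior to $I$. We allow $T$ to be continuous at a breakpoint. Rescaling by $R$ multiplies all lengths by $R$.

Each cylinder is a half-open interval, an intersection of intervals whose endpoints are linear in the lengths $|I_a|$. So, for a fixed permutation, $\mu$ depends continuously on the lengths, even when some of them tend to zero.

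**Lemma 4.** *The return map to $J=I_a$, partitioned by return words, exchanges at most $d$ intervals. If it exchanges exactly $d$, its breakpoints can be numbered $\beta'_1,\dots,\beta'_{d-1}$ so that $\beta_j$ is the first breakpoint of $T$ on the forward orbit of $\beta_j'$.*

*Proof.* Let $\beta'_j$ be the first of $T^{-1}\beta_j,T^{-2}\beta_j,\dots$ lying in the interior $J^\circ$, if there is one. Let $L$ be a component of $J^\circ\setminus\{\beta'_j\}_j$. Let $n\geq1$ be the first time that $T^nL$ meets $J^\circ$.

No $T^iL$ with $1\le i\le n$ contains a point $\beta_j$, since $L$ would then contain $\beta_j'$. Inductively, each $T^iL$ is an open interval inside a single $I_b$. So the return word is constant on $L$, and there are at most $d$ return words.

If there are $d$, then all the $\beta'_j$ exist, are distinct, and are the breakpoints of the return map. The orbit of $\beta_j'$ cannot meet another $\beta_i$ before $\beta_j$, since that would give $\beta_i'=\beta_j'$. ∎

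Assume $d\ge2$. For $f,g\in\Lambda^d$ define $\Lambda$-valued functions on $I$ by
$$G_f(y)=\sum_{n\ge0}z(n,y)f_{y_n},\qquad H_g(y)=\sum_{n\ge1}\tilde z(-n,y)\,g_{y_{-n}}.$$
After truncation to any half-line $(-\infty,L]$, these are right-continuous step functions of $y$. Let $\partial^+f\in\Lambda^{d-1}$ list the jumps of $G_f$ at the breakpoints of $T$. Let $\partial^-g$ list the jumps of $H_g$ at the breakpoints of $T^{-1}$.

The following rule is immediate from the definition of $G_f$.

> $(*)$ Let $y$ be interior to $I$. If $T^ny=\beta_j$ is the first breakpoint on its forward orbit, the jump of $G_f$ at $y$ is $z(n,y)(\partial^+f)_j$. If the orbit meets no breakpoint, the jump is zero.

The same rule holds for $H_g$, with backward orbits and the factor $\tilde z(-n,y)$.

If $\partial^+f=0$, then $G_f$ is constant by $(*)$. The relation $G_f(y)=f_{y_0}+z_{y_0}G_f(Ty)$ then makes $f$ a multiple of $1-z$. Conversely, $G_{1-z}=1$. Likewise, $H_g(Ty)=z_{y_0}(g_{y_0}+H_g(y))$ and $H_{1-\tilde z}=-1$. Therefore
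$$\ker\partial^+=\Lambda(1-z),\qquad\ker\partial^-=\Lambda(1-\tilde z), \tag{7}$$
and both maps are onto.

In the module $\mathcal N$ of §3, $\rho$ determines $p$. So the $\mathcal K$-span of $\mathcal N$ is the graph of a linear functional on a subspace. By extension of scalars, so is its $\Lambda$-span
$$\mathcal N_\Lambda\subset(\Lambda^d\otimes\Lambda^d)\oplus\Lambda.$$
By (1) and (7), $\mathcal N_\Lambda$ contains $\ker(\partial^-\otimes\partial^+)\oplus0$. Consequently the subspace
$$\mathcal G=\big\{((\partial^-\otimes\partial^+)\rho,\ p):(\rho,p)\in\mathcal N_\Lambda\big\}\subset\Lambda^{(d-1)^2}\oplus\Lambda$$
does not contain $(0,1)$.

For $0\neq u\in\Lambda$ let $[u]$ be the modulus of the coefficient of its leftmost atom, and let $[0]=0$. Then $[uv]=[u][v]$, and $[u]=1$ for monomials. Write a basis of $\mathcal G$ as the rows of a matrix, and let $\Delta$ range over its maximal minors. If $\mathcal O$ has a Golay identity, define
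$$\ell(\mathcal O)=\frac{\max\{[\Delta]:\Delta\text{ uses the last column}\}}{\max\{[\Delta]:\Delta\text{ omits the last column}\}}. \tag{8}$$
The denominator is positive because $(0,1)\notin\mathcal G$. The numerator is positive because the last column is nonzero. A change of basis multiplies all the minors by the same element. So $\ell(\mathcal O)\in(0,\infty)$ is well defined. If there is no Golay identity, put $\ell(\mathcal O)=0$.

**Proposition 5.**

1. *Rescaling by $R$ multiplies $\ell$ by $R$.*
2. *Suppose almost every orbit meets $I_a$, and the return system $\mathcal O'$ to $I_a$ has exactly $d$ intervals. Then $\ell(\mathcal O')=\ell(\mathcal O)$.*
3. *The function $\ell$ is universally measurable in the lengths, heights and phases.*

*Proof.* (1) Rescaling applies the field automorphism $\delta_\tau\mapsto\delta_{\tau/R}$, which preserves $[\,\cdot\,]$. It also multiplies $\gamma$, and hence the last column, by $R$.

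(2) On $I_a$ we have $G'_{Mf}=G_f$ and $H'_{\tilde Mg}=H_g$, where the tilde acts entrywise. Lemma 4 and $(*)$ give
$$\partial'^{+}M=\Pi^+\partial^+,$$
where $\Pi^+$ is a permutation matrix times a diagonal matrix of monomials.

If $Mf=0$, it follows from (7) that $f$ is a multiple of $1-z$. Since $M(1-z)=1-z'\ne0$, we get $f=0$. Thus $M$ and $\tilde M$ are invertible over $\mathcal K$.

The backward rule gives $\partial'^{-}\tilde M=\Pi^-\partial^-$, where each row of $\Pi^-$ has at most one nonzero entry, a monomial. The left side has rank $d-1$. So $\Pi^-$ is also a permutation matrix times a diagonal matrix of monomials.

By (4), the map $(\rho,p)\mapsto((\tilde M\otimes M)\rho,p)$ sends $\mathcal N$ into $\mathcal N'$. After clearing denominators, every element of $\mathcal N'$ arises in this way. So the map sends $\mathcal N_\Lambda$ onto $\mathcal N'_\Lambda$, and
$$\mathcal G'=\big((\Pi^-\otimes\Pi^+)\oplus1\big)\mathcal G .$$
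This permutes the minors of each kind in (8) and multiplies them by monomials. So $\ell$ is unchanged.

(3) The measures $\gamma_{ab}$ are supported in $\Gamma=\sum_a\mathbb Zh_a$. Splitting along cosets shows that $\mathcal N$ is generated by pairs supported in $\Gamma$. Such pairs are coded by finitely supported arrays on $\mathbb Z^d$, which form a standard Borel space independent of $\mathcal O$.

Membership in $\mathcal N$ and the numbers $[\Delta]$ are Borel in $\mathcal O$ and the arrays. So the condition $\dim\mathcal G\ge k$ defines an analytic set. So does the existence of $k$ coded elements of $\mathcal N$ whose images in $\mathcal G$ are independent and give a ratio (8) greater than $t$. Hence each set $\{\ell>t\}$ lies in the $\sigma$-algebra generated by the analytic sets. ∎

## 6. Proof of Theorem A

### Reduction to ergodic IETs

An IET has only finitely many non-atomic ergodic invariant probability measures [KH, §14.5]. So any invariant measure is a finite combination of these, plus a measure on periodic points. The measure $\sigma$ is additive in $\mu$.

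There are countably many periodic itineraries. For each of them $\gamma$ is invariant under a monomial $c\,\delta_\tau$ with $\tau>0$, so it contributes a pure point measure to $\sigma$. Pure point measures are singular to all Rajchman measures.

The distribution function of a non-atomic ergodic measure turns $T$ into a Lebesgue-ergodic IET with the same coding and no more intervals. It thus suffices to treat such IETs. They have no periodic points.

### Renormalization

Let $\mathcal O$ be an ergodic weighted $d$-IET, normalized to area one. Put $J_0=I$. Given the return system to $J_k$, let $J_{k+1}$ be one of its intervals for which length times height is largest. By Lemma 4, all these return systems have at most $d$ intervals. By ergodicity, they all have area one.

Let $\mathcal O_k$ be the return system to $J_k$ rescaled by $R_k=1/|J_k|$. The letter $J_{k+1}$ has height at least $1/(d|J_{k+1}|)$, and it begins every return word to $J_{k+1}$. So, for $k\ge1$, the system $\mathcal O_k$ has length one, area one, and all heights at least $1/d$.

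Also $R_k\to\infty$. Suppose not. Then the return times from $J_{k+1}$ to $J_k$ are bounded, so the corresponding translations lie in a finite set. Their sizes are at most $|J_k|-|J_{k+1}|\to0$. They therefore eventually vanish, which produces periodic points.

Every subsequence of $(\mathcal O_k)$ has a further subsequence along which the permutation is constant, the lengths converge, and the heights of letters with positive limit length converge. These letters form a limit IET. The first three hypotheses of Proposition 3 hold along such a subsequence.

### Every weighted IET is singular

Suppose not, and take a counterexample $\mathcal O$ with $d$ minimal. We may assume it is ergodic, so $d\ge2$.

If some limit IET had fewer than $d$ intervals, it would be singular for all phases, by minimality. Proposition 3 would then make $\mathcal O$ singular. So there is $c>0$ such that every $\mathcal O_k$ has exactly $d$ intervals, all of length at least $c$.

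Let $\mathcal C$ be the space of weighted $d$-IETs of length one and area one, with all lengths at least $c$ and all heights at least $1/d$. Their heights are at most $1/c$, so $\mathcal C$ is compact. Let $\mathcal P\subset\mathcal C^2$ consist of the pairs whose second member is the rescaled return system of the first to one of its intervals.

The set $\mathcal P$ is closed. Indeed, the return words have length at most $d/c^2$. Along a convergent sequence of pairs we may therefore fix the permutations, the chosen interval and the $d$ return words. The lengths of the corresponding cylinders converge to positive limits, and the weights converge. Equality of the areas ensures that almost every orbit still meets the chosen interval.

For $(\mathcal X,\mathcal X')\in\mathcal P$, Proposition 5 gives
$$\ell(\mathcal X')\ge(1-c)^{-1}\ell(\mathcal X). \tag{9}$$

Since $\mathcal O$ is not singular, there is a bounded set $E$ of positive measure consisting of good points for one letter $o$, with densities $D(\omega)$ in a compact subset of $(0,\infty)$. Define $\mathcal O_k^\omega$ and $f^{k,\omega}$ as in (6), using $J_k$ and $R_k$. Then $(\mathcal O_k^\omega,\mathcal O_{k+1}^\omega)\in\mathcal P$, and $f^{k,\omega}$ is supported in $[0,1/c]$. Moreover,
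$$\hat f_a^{k,\omega}(\xi)=R_k^{-1/2}\hat M^k_{ao}(\omega+\xi/R_k).$$
The measure $M^k_{ao}$ has $O(R_k)$ atoms, uniformly separated and of modulus one. The mean-square bound for exponential sums with separated frequencies gives $\int_E|\hat f_a^{k,\omega}(\xi)|^2d\omega\le C$, uniformly in $k$ and $\xi$. Hence
$$\sup_k\int_E\|f^{k,\omega}\|_{H^{-1}}^2\,d\omega<\infty. \tag{10}$$

Choose $(k,\omega)$ uniformly in $\{1,\dots,N\}\times E$. By (10), the laws of
$$\big(\mathcal O_k^\omega,\ \mathcal O_{k+1}^\omega,\ f^{k,\omega},\ D(\omega)\big)$$
are tight in $\mathcal P\times(H^{-2})^d\times(0,\infty)$. Let $(\mathcal X,\mathcal X',f,D)$ be a subsequential limit in law as $N\to\infty$. The first two marginals differ by $O(1/N)$ in total variation. So $\mathcal X$ and $\mathcal X'$ have the same law.

Apply (6) to a countable dense set of test functions. It follows that, almost surely,
$$\sum_{a,b}\tilde f_af_b\,\gamma_{ab}(\mathcal X)=D\delta_0 .$$
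By Proposition 1, $\ell(\mathcal X)>0$ almost surely. Then (9) gives $\ell(\mathcal X')>\ell(\mathcal X)$ almost surely. This is impossible, because $\arctan\ell(\mathcal X')$ and $\arctan\ell(\mathcal X)$ have the same expectation.

### Conclusion

All limit IETs are now known to be singular for all phases. So Proposition 3 applies to every ergodic weighted IET. By the reduction above, $\sigma$ is singular to every Rajchman measure, for every weighted IET and every invariant measure.

We may refine the partition by adding arbitrary breakpoints. The vectors $P\varphi$ of all such refinements include the functions $1_J(y)\varphi(t)$, with $J$ any short interval and $\varphi$ supported under the roof. They therefore span a dense subspace. By (2), $(U_\tau)$ is nowhere mixing. This proves both parts of Theorem A.

A translation flow is a finite union of special flows over IETs under step functions. A directional billiard flow in a rational polygon unfolds to a translation flow. ∎

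## 7. Proof of Theorem B

Let $(X,\mu)$ be the substitution subshift on $d$ letters, with its unique invariant probability measure. Write $\mathcal O(h,x)=(\mu,h,x)$. All words below belong to the language of $X$.

We use Mossé's recognizability theorem [Mo; Qu, Ch. 5] in the following form. The sets $T^j\zeta^n[a]$, $0\le j<|\zeta^n(a)|$, partition $X$. The map $\zeta^n$ conjugates the shift to the return map to $\zeta^nX$, and $\mu(\zeta^nB)=\theta^{-n}\mu(B)$.

Thus the return system of $\mathcal O(h,x)$ to $\zeta^nX$, rescaled by $\theta^n$, is $\mathcal O(\theta^{-n}A^nh,A^nx)$. The vectors $P\varphi$ of these return systems span a dense subspace. Indeed, away from the ends of a block $\zeta^n(a)$, a cylinder function is determined by $a$ and the position in the block.

So it suffices to prove the assertions for the measure $\sigma$ of $\mathcal O(s,0)$, for every positive $s$. Fix $s$, and let $v=\lim\theta^{-n}A^ns$. Then $Av=\theta v$.

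For $x\in\mathbb T^d$ and $u\in\mathbb C^d$ put
$$\Phi_{x,u}(w)=\sum_ju_{w_j}\,e(x_{w_0}+\dots+x_{w_{j-1}}),\qquad m_{x,u}(N)=\max_{|w|\le N}|\Phi_{x,u}(w)| .$$

**Lemma 6.** *Let $\omega$ be good for $\mathcal O(h,x)$, with letter $o$ and density $D$. Let $u$ be the coordinate vector of $o$. Then, for all large $N$,*
$$K^{-1}\sqrt{DN}\le m_{x-\omega h,u}(N)\le K\sqrt{DN},$$
*where $K$ depends only on $\zeta$ and $h$.*

*Proof.* Drop the subscripts on $\Phi$ and $m$. Let $S_R=P\varphi$, where $\varphi(t)=e(\omega t)1_{(-R,0]}(t)\,u$. Then $|S_R(y,t)|=|\Phi(w)|$, where $w$ consists of the letters beginning in the time interval $[t,t+R)$. By (2) and (5), $\|S_R\|^2\sim DR$. This gives the lower bound.

Let $w$ have length $N$ and total height $R$. By primitivity, $w$ occurs in every $\zeta^n(a)$, for some $n$ with $\theta^n=O(N)$. Mark one occurrence in each such block. The points lying at most $N\min h/16$ after the start of a marked occurrence form a set whose measure is bounded below in terms of $\zeta$ and $h$. On this set,
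$$|S_R|\ge|\Phi(w)|-2m(\lceil N/16\rceil).$$
Hence $|\Phi(w)|\le2m(\lceil N/16\rceil)+C\|S_R\|$. For large $j$ we obtain
$$m(16^j)\le2m(16^{j-1})+C'\sqrt D\,4^j.$$
So $\limsup_j4^{-j}m(16^j)\le2C'\sqrt D$, which gives the upper bound. ∎

Let $Z\subset\mathbb T^d$ be the set of all limit points of the sequences $(A^n(x-tv))_n$, where $x\in\mathbb T^d$ and $t$ is good for $\mathcal O(v,x)$.

**Lemma 7.** *If $0\in\overline Z$, then $A$ has an eigenvalue of modulus $\sqrt\theta$.*

*Proof.* Take such $x$ and $t$, with $u$ and $D$ as in Lemma 6. Put $\xi=x-tv$ and $u^n_a=(D\theta^n)^{-1/2}\Phi_{\xi,u}(\zeta^n a)$. Then
$$\Phi_{\xi,u}(\zeta^nw)=(D\theta^n)^{1/2}\,\Phi_{A^n\xi,u^n}(w).$$
We have $|\zeta^na|\asymp\theta^n$, and every word consists of some $\zeta^n(w)$ flanked by two words of length $O(\theta^n)$. So Lemma 6 gives, for large $n$ and all $N\ge1$,
$$K_1^{-1}\sqrt N-K_1\le m_{A^n\xi,u^n}(N)\le K_1\sqrt N,$$
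where $K_1$ depends only on $\zeta$ and $v$.

The pairs (phase, vector) satisfying these inequalities for all $N$ form a compact set. Since $0\in\overline Z$, this set contains a pair $(0,u_*)$.

The upper bound, applied to the words $\zeta^n(a)$, gives $A^nu_*=O(\theta^{n/2})$. Suppose no eigenvalue has modulus $\sqrt\theta$. By the Jordan decomposition, $A^nu_*=O(\theta^{\kappa n})$ for some $0<\kappa<1/2$. A word of length $N$ is a concatenation of blocks $\zeta^j(a)$ with $\theta^j=O(N)$, with boundedly many blocks for each $j$. So $m_{0,u_*}(N)=O(N^\kappa)$. This contradicts the lower bound. ∎

**Lemma 8.** *For any linear maps $B_n:\mathbb R^r\to\mathbb R^d$ there is a linear map $B$ such that, for almost every $t$, the point $Bt$ is a limit point of $(B_nt)$ in $\mathbb T^d$.*

*Proof.* Pass to a subsequence along which, for every $k\in\mathbb Z^d$, the vector $B_n^{\mathsf T}k$ either converges or tends to infinity. The $k$ of the first kind form a subgroup $L$. Choose $B$ with $B^{\mathsf T}=\lim B_n^{\mathsf T}$ on the real span of $L$.

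Let $t$ be uniformly distributed on any set $E$ of finite positive measure. By the Riemann–Lebesgue lemma, the law of $(B_n-B)t$ tends to Haar measure on $L^\perp\subset\mathbb T^d$, whose support contains $0$. So $(B_n-B)t$ cannot avoid a fixed neighbourhood of $0$ for all $t\in E$ and all large $n$. The lemma follows. ∎

**Proof of part 1.** Suppose that $\mathcal O(s,0)$ is not singular. By Lemma 8 there is $\eta\in\mathbb R^d$ such that $\omega\eta$ is a limit point of $-\omega A^ns$ for almost every $\omega$.

Take such an $\omega$ that is also good. Apply (6) to $\zeta^nX$ with $R=\theta^n$. The measures $f_a$ have uniformly bounded supports. By Lemma 6 they have uniformly bounded primitives, so they are bounded in $H^{-1}$. Pass to a limit along a subsequence on which $-\omega A^ns\to\omega\eta$, and apply Proposition 1. We find that $\mathcal O(v,\omega\eta)$ has a Golay identity. This holds for uncountably many $\omega$.

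We claim that it then holds for all but countably many $\omega$. Translate and normalize an identity so that $p(\{0\})=1$, and restrict $\rho$ and $p$ to the countable group $\sum\mathbb Zv_a$. Some finite subset $F$ of this group then supports such an identity for uncountably many $\omega$.

The existence of a normalized identity supported in $F$ is the solvability of a countable linear system in finitely many unknowns. Its coefficients are entire functions of $\omega$. The ranks of its matrix and of its augmented matrix are constant outside a countable set. They agree for uncountably many $\omega$, so they agree outside a countable set. This proves the claim.

A Golay identity gives $\sum\hat\rho_{ab}\Sigma_{ab}=\hat p(t)\,dt$, and $\hat p\ne0$ almost everywhere. So, for almost every $\omega$, almost every $t$ is good for $\mathcal O(v,\omega\eta)$.

Apply Lemma 8 to $B_n(\omega,t)=A^n(\omega\eta-tv)$. We obtain a linear map $B$ with $B(\omega,t)\in Z$ for a dense set of $(\omega,t)$. Letting $(\omega,t)\to0$ gives $0\in\overline Z$. By Lemma 7, this contradicts the hypothesis on $A$. ∎

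**Proof of part 2.** By irreducibility, the coordinates of $v$ are rationally independent. Fix $x\in\mathbb T^d$. For $t$ uniformly distributed on any set of finite positive measure, the law of $A^n(x-tv)=A^nx-t\theta^nv$ tends to Haar measure on $\mathbb T^d$. As in Lemma 8, $0$ is a limit point for almost every $t$.

If $\mathcal O(v,x)$ were not singular, we would have $0\in Z$, which Lemma 7 excludes. So $\mathcal O(v,x)$ is singular for every $x$. Proposition 3, applied to the rescaled return systems $\mathcal O(\theta^{-n}A^ns,0)$, completes the proof. ∎

## References

- [BFGR] M. Baake, N. P. Frank, U. Grimm, E. A. Robinson, *Geometric properties of a binary non-Pisot inflation and absence of absolutely continuous diffraction*, Studia Math. 247 (2019).
- [BGM] M. Baake, F. Gähler, N. Mañibo, *Renormalisation of pair correlation measures for primitive inflation rules and absence of absolutely continuous diffraction*, Comm. Math. Phys. 370 (2019).
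- [Be] P. Berk, *On disjointness of 3-IETs from mixing and lightly mixing systems*, arXiv:2610.16657.
- [BeS] A. Berlinkov, B. Solomyak, *Singular substitutions of constant length*, arXiv:1705.00899.
- [BuS1] A. I. Bufetov, B. Solomyak, *A spectral cocycle for substitution systems and translation flows*, J. Anal. Math. 141 (2020).
- [BuS2] A. I. Bufetov, B. Solomyak, *On substitution automorphisms with pure singular spectrum*, arXiv:2003.11287.
- [Ka] A. Katok, *Interval exchange transformations and some special flows are not mixing*, Israel J. Math. 35 (1980).
- [KH] A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge University Press, 1995.
- [KL] A. Kanigowski, M. Lemańczyk, *Spectral theory of dynamical systems*, arXiv:2006.11616.
- [MS] J. Marshall-Maldonado, B. Solomyak, *Quantitative weak mixing for typical Salem substitution suspension flows*, arXiv:2601.15035.
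- [MT] J. Milnor, W. Thurston, *On iterated maps of the interval*, Lecture Notes in Math. 1342, 1988.
- [Mo] B. Mossé, *Reconnaissabilité des substitutions et complexité des suites automatiques*, Bull. Soc. Math. France 124 (1996).
- [Qu] M. Queffélec, *Substitution Dynamical Systems: Spectral Analysis*, 2nd ed., Lecture Notes in Math. 1294, 2010.
- [RS] H. Rajabzadeh, P. Safaee, *Twisted cocycle for interval exchange transformations: Invariant structures and Lyapunov spectrum*, arXiv:2501.16824.
- [Re] C. Remling, *The absolutely continuous spectrum of Jacobi matrices*, Ann. of Math. 174 (2011).
- [So] B. Solomyak, *On the Lyapunov spectrum of the twisted cocycle for substitutions*, arXiv:2502.14308.
- [Ve] W. A. Veech, *The metric theory of interval exchange transformations I: Generic spectral properties*, Amer. J. Math. 106 (1984).
- [Ya] R. Yaari, *Uniformly distributed orbits in $\mathbb T^d$ and singular substitution dynamical systems*, arXiv:2108.13882.
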